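\documentclass[10pt]{article}

\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[english]{babel}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}
\newtheorem{ex}{Example}

\newcommand{\mR}{\mathbb{R}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\Vr}{V_{\rm reg}}
\newcommand{\Vg}{V_{\rm gen}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Eig}{Eig}

\begin{document}

\title{The support of the Dunkl translation and Horn's inequalities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Dunkl translation is given by a distribution which expresses the product of two Dunkl kernels as a superposition of Dunkl kernels. We prove that, for every Weyl group and every non-negative multiplicity function, its support satisfies all the inequalities of Horn's eigenvalue problem for the corresponding compact Lie algebra. For almost every multiplicity function these inequalities describe the support of the translation kernel exactly, up to the action of the group. The inclusion extends to all finite reflection groups, with a cone defined by induction on the rank.

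The proof starts from a Laplace transform in auxiliary variables. In the Laplace domain, a product of Dunkl kernels satisfies a differential system with simple poles on explicit hyperplanes. This gives a unique continuation principle, and the singularities that could obstruct it are governed by groups of lower rank.

One of the lemmas also yields the geometric Paley--Wiener theorem conjectured by de Jeu.

~\\
{\em Keywords}: Dunkl kernel, Dunkl translation, Product formula, Horn's problem, Laplace transform

~\\
{\em Mathematics Subject Classification:} 33C52, 43A32, 15A42
\end{abstract}

\tableofcontents

\section{Introduction}

In Dunkl analysis the exponential function is replaced by the Dunkl kernel $E(x,\xi)$, which depends on a finite reflection group $W$ and a multiplicity function $\kappa\ge0$ \cite{D,deJ}. The addition law of the exponential becomes a product formula
\[
E(x,\xi)E(y,\xi)=\langle\gamma_{x,y},E(\cdot,\xi)\rangle ,
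\]
and the compactly supported distribution $\gamma_{x,y}$ defines the Dunkl translation \cite{Tr}. For $W=\mathbb{Z}_2^n$ it is explicit \cite{R1}. For general $W$ it has been an open problem to determine where it is supported.

The closest earlier result is due to Amri, Anker and Sifi \cite{AAS}. For crystallographic root systems they proved that every $z\in\supp\gamma_{x,y}$ satisfies
\begin{equation}\label{aas}
z_+\preceq x_++y_+,\qquad z_+\succeq x_++w_0y_+,\qquad z_+\succeq y_++w_0x_+,
\end{equation}
where $x_+$ is the dominant point of $Wx$, $w_0$ is the longest element and $\preceq$ is the dominance order. For arbitrary groups there are bounds in terms of Euclidean balls \cite{Tr,R3,DH}. The related question for the measures representing Dunkl's intertwining operator is treated in \cite{JJLW}.

Much more is known when $\kappa$ is one of the few multiplicities that come from a symmetric space. The symmetrization of $\gamma_{x,y}$ then describes a sum of two random matrices with given spectra, and its support is the polytope of Horn's problem \cite{Kl,KT,BS,Ku}. This polytope has in general many more facets than (\ref{aas}) provides, and it depends only on $W$ \cite{KLM}. Our purpose is to show that it governs the support for all $\kappa\ge0$, although there are then no matrices to add and $\gamma_{x,y}$ need not be positive.

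One step of our proof parallels an idea of Constales, De Bie and Lian \cite{CDL}, see also \cite{DL}. They inserted an auxiliary variable in the dihedral Dunkl kernel and found that its Laplace transform is built from powers of explicit linear factors. Their closed formula needs the dihedral Poisson kernel, but the linear factors survive for all groups, and for products of kernels, as the poles of a differential system. To see this in rank one, put
\[
F(s;x,y,z)=\int_0^\infty e^{-st}\,t^{2\kappa}E(x,t)E(y,t)E(z,t)\,dt .
\]
If $\sigma^1,\sigma^2,\sigma^3$ change the signs of $x,y,z$, an integration by parts gives
\[
-\bigl(s+i(x+y+z)\bigr)\,\partial_sF=F+\kappa(\sigma^1+\sigma^2+\sigma^3-1)F .
\]
The translation kernel is recovered at $s=0$. It can therefore be singular only when $x\pm y\pm z=0$, that is, on the boundary of the region given by the triangle inequalities.

In higher rank many of the polar hyperplanes pass outside the Horn cone. We show that the kernel is smooth across such a hyperplane unless the kernel of a parabolic subgroup is supported there. Since the poles are simple, a smooth solution that vanishes on one side also vanishes on the other. This allows an induction on the rank.

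Our results are as follows. The identity in the Laplace domain is Theorem \ref{laplace}, the differential system is Theorem \ref{system}, and the continuation principle is Theorem \ref{uc}. The main result, Theorem \ref{main}, confines the support to a recursively defined cone for every $W$ and every $\kappa\ge0$. For Weyl groups, Theorem \ref{weyl} identifies this cone with the Horn cone and shows that the bound is attained for almost every $\kappa$. Symmetric and dihedral groups are made explicit in Corollaries \ref{typeA} and \ref{dihedral}. On the way we obtain de Jeu's Paley--Wiener conjecture \cite{deJ2} in Corollary \ref{pw}.

Section \ref{prelim} collects the background. Section \ref{kernel} contains the analysis of the translation kernel, and Section \ref{support} applies it to the support.

\section{Preliminaries}\label{prelim}

Let $V$ be a Euclidean space of dimension $n$ and $\cR$ a reduced root system in $V$, not necessarily crystallographic, with positive subsystem $\cR_+$, reflections $r_\alpha$ and reflection group $W$. We assume that $\cR$ spans $V$. This is no restriction, because the translation is the ordinary one in the directions orthogonal to $\cR$. We write $\Vr$ for the complement of the reflecting hyperplanes and $C$ for the open positive chamber. For a $W$-invariant function $\kappa:\cR\to[0,\infty)$, the Dunkl operators and the weight are
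\[
T_vf(x)=\partial_vf(x)+\sum_{\alpha\in\cR_+}\kappa(\alpha)\ip{\alpha}{v}\frac{f(x)-f(r_\alpha x)}{\ip{\alpha}{x}},\qquad
\upsilon(x)=\prod_{\alpha\in\cR_+}|\ip{\alpha}{x}|^{2\kappa(\alpha)} .
\]
The weight is homogeneous of degree $2\langle\kappa\rangle$, where $\langle\kappa\rangle=\sum_{\alpha\in\cR_+}\kappa(\alpha)$. The Dunkl Laplacian is denoted by $\Delta_\kappa$. We use the following known facts.

\begin{itemize}
\item[(D1)] \cite{O,deJ} The Dunkl kernel is the real analytic function on $V\times V$ with $T_vE(\cdot,\xi)=-i\ip{v}{\xi}E(\cdot,\xi)$ and $E(0,\xi)=1$. It is symmetric, and $E(gx,g\xi)=E(x,\xi)$, $E(tx,\xi)=E(x,t\xi)$ for $g\in W$, $t\in\mR$.
\item[(D2)] \cite{R2} We have $E(x,\xi)=\int e^{-i\ip{v}{\xi}}d\mu_x(v)$ with a probability measure $\mu_x$ on the convex hull of $Wx$. In particular $|E|\le1$.
\item[(D3)] \cite{deJ} On the Schwartz space $\mathcal{S}$, the operators $T_v$ are skew-symmetric with respect to $\upsilon(x)dx$. The Dunkl transform $\hat f(\xi)=\int f(x)E(x,\xi)\upsilon(x)dx$ is an automorphism of $\mathcal{S}$, with $\widehat{T_vf}=i\ip{v}{\xi}\hat f$ and $f(x)=c\int\hat f(\xi)E(-x,\xi)\upsilon(\xi)d\xi$ for a constant $c\neq0$.
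\item[(D4)] \cite{O,deJ} For complex $\kappa$ with ${\rm Re}\,\kappa\ge0$, (D1) and (D3) remain true and $|E|\le|W|^{1/2}$. The kernel is holomorphic in $\kappa$ in a neighbourhood of this set.
\end{itemize}

The Dunkl translation is defined for $f\in\mathcal{S}$ by
\[
\tau_xf(y)=\langle\gamma_{x,y},f\rangle=c\int_V\hat f(\xi)E(-x,\xi)E(-y,\xi)\upsilon(\xi)d\xi ,
\]
which is continuous in $(x,y)$. To treat the three variables symmetrically, we introduce
\[
\Lambda(f_1,f_2,f_3)=\int_V\hat f_1\hat f_2\hat f_3\,\upsilon\,d\xi
=c^{-1}\iint\langle\gamma_{x,y},f_3(-\,\cdot)\rangle f_1(x)f_2(y)\upsilon(x)\upsilon(y)\,dx\,dy .
\]
Let $\Sigma=\Sigma(\cR,\kappa)\subset V^3$ be the support of $\Lambda$. Thus a point lies outside $\Sigma$ if it has an open neighbourhood $N_1\times N_2\times N_3$ such that $\Lambda$ vanishes for all $f_j\in C_c^\infty(N_j)$. By partitions of unity, $\Lambda$ vanishes on every open product set disjoint from $\Sigma$. The second expression for $\Lambda$ shows that
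\begin{equation}\label{sigma}
\Sigma=\overline{\{(x,y,-z):z\in\supp\gamma_{x,y}\}} .
\end{equation}
For $V=\{0\}$ we have $\Sigma=\{0\}$. The next observation will let us ignore the walls.

\begin{lemma}\label{dense}
If $V'\subset V$ is open and of full measure, then $\Sigma\cap(V')^3$ is dense in $\Sigma$.
\end{lemma}

\begin{proof}
Let $N_1\times N_2\times N_3$ be open and disjoint from $\Sigma\cap(V')^3$. Then $\Lambda$ vanishes for $f_j\in C_c^\infty(N_j\cap V')$. Since $|E|\le 1$, the form $\Lambda$ is continuous in each argument for the norm of $L^1(\upsilon\,dx)$ when the other two are fixed in $\mathcal{S}$. So we can replace $N_j\cap V'$ by $N_j$, for one index $j$ at a time.
\end{proof}

We call a unit vector $\omega$ an \emph{edge} if $\cR_\omega=\cR\cap\omega^\perp$ spans $\omega^\perp$. The edges form a finite $W$-invariant set, and every closed chamber is generated as a cone by $n$ of them. We write $W_\omega$ for the group of $\cR_\omega$ and $\pr_\omega$ for the orthogonal projection onto $\omega^\perp$, applied componentwise to triples. Objects attached to the root system $\cR_\omega$ in $\omega^\perp$ and to the restriction of $\kappa$ carry a superscript, as in $E^\omega$, $\upsilon^\omega$, $\Sigma^\omega$. Finally, $\Vg$ is the set of $x\in\Vr$ for which the numbers $\ip{x}{\omega}$, with $\omega$ running through the edges, are pairwise distinct. It is $W$-invariant, and its complement is a finite union of hyperplanes.

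\section{The kernel of the Dunkl translation}\label{kernel}

For $P=(x_1,x_2,x_3)\in V^3$ we put
\[
X(P)=x_1+x_2+x_3,\qquad U(P,\xi)=\upsilon(\xi)E(x_1,\xi)E(x_2,\xi)E(x_3,\xi).
\]
The group $W^3$ acts on $V^3$ componentwise. The notation $O(\rho^{-\infty})$ means $O(\rho^{-M})$ for every $M$, as $\rho\to\infty$.

\subsection{Finite speed of propagation}

We begin with an energy estimate, of the kind used for the Dunkl wave equation in \cite{BO}. For balls, the conclusion is essentially the support theorem of \cite{DH}.

\begin{lemma}\label{speed}
Let $A$ be closed and $S$ compact and convex, both non-empty and $W$-invariant. Let $f\in\mathcal{S}$ be supported in $A$, and let $b(\xi)=\int e^{-i\ip{v}{\xi}}d\mu(v)$ with a finite complex measure $\mu$ on $S$. Then $b\hat f$ is the Dunkl transform of a Schwartz function supported in $A+S$.
\end{lemma}

\begin{proof}
We have $b\hat f\in\mathcal{S}$. By the inversion formula and Fubini's theorem we may assume that $b(\xi)=e^{-i\ip{v}{\xi}}$ with $v\in S$. Define $u_t\in\mathcal{S}$ by $\hat u_t=e^{-it\ip{v}{\xi}}\hat f$, so that $\partial_tu_t=-T_vu_t$.

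For $t\ge0$ put $d(t,x)={\rm dist}(x,A+tS)$. This function is Lipschitz and $W$-invariant in $x$. Since $tS+hv\subset(t+h)S$, we have $d(t+h,x+hv)\le d(t,x)$ for $h\ge0$. Average $d(t+t',x+x')$ against a non-negative mollifier which is radial in $x'$ and supported in $t'>0$. This gives smooth $W$-invariant functions $d_\varepsilon$, converging uniformly to $d$, with $(\partial_t+\partial_v)d_\varepsilon\le0$. Invariance implies $T_v(d_\varepsilon u_t)=d_\varepsilon T_vu_t+(\partial_vd_\varepsilon)u_t$. Hence, by skew-symmetry,
\[
\frac{d}{dt}\int d_\varepsilon|u_t|^2\upsilon\,dx=\int(\partial_td_\varepsilon+\partial_vd_\varepsilon)|u_t|^2\upsilon\,dx\le0 .
\]
In the limit we get $\int d(1,x)|u_1|^2\upsilon\,dx\le\int d(0,x)|f|^2\upsilon\,dx=0$. So $u_1$ vanishes outside $A+S$.
\end{proof}

The first consequence is the known triangle inequality \cite{Tr}.

\begin{lemma}\label{triangle}
On $\Sigma$, each $|x_j|$ is at most the sum of the other two.
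\end{lemma}

\begin{proof}
By symmetry take $j=3$. Let $f_1,f_2$ be supported in the closed balls of radii $a_1,a_2$ about the origin, and $f_3$ outside the closed ball of radius $a_1+a_2$. For $|x|\le a_1$, (D2) and Lemma \ref{speed} give $E(x,\cdot)\hat f_2=\hat h$ with $h$ supported in the latter ball. Then $\int\hat h\hat f_3\upsilon\,d\xi=c^{-1}\int h(-z)f_3(z)\upsilon(z)dz=0$. Integrating against $f_1(x)\upsilon(x)dx$ gives $\Lambda(f_1,f_2,f_3)=0$.
\end{proof}

The second consequence converts information on the support into decay.

\begin{lemma}\label{decay}
Suppose that the orbit $W^3P_0$ does not meet $\Sigma$. Then $P_0$ has a neighbourhood on which
\[
\int_Vb(\xi/\rho)U(P,\xi)\,d\xi=O(\rho^{-\infty}),
\]
uniformly in $P$ and uniformly for $b$ in any bounded subset of $\mathcal{S}$.
\end{lemma}

\begin{proof}
Write $P_0=(x_1^0,x_2^0,x_3^0)$. Choose $\delta>0$ such that $\Lambda(f_1,f_2,f_3)=0$ whenever each $f_j$ is supported within distance $2\delta$ of $Wx_j^0$. Write $b(\xi)=\int\varphi(v)e^{-i\ip{v}{\xi}}dv$. Cutting off $\varphi$ smoothly at scale $\delta\rho$, we split $b=b_1+b_2$, where $b_1$ comes from $|v|\le\delta\rho$ and every Schwartz seminorm of $b_2$ is $O(\rho^{-\infty})$. As $|U|\le\upsilon$, the contribution of $b_2$ is $O(\rho^{-\infty})$.

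Now let each $f_j$ be supported within distance $\delta$ of $x_j^0$. By Lemma \ref{speed}, $b_1(\xi/\rho)\hat f_3(\xi)$ is the transform of a function supported within distance $2\delta$ of $Wx_3^0$. Therefore $\int b_1(\xi/\rho)\hat f_1\hat f_2\hat f_3\upsilon\,d\xi=0$. It follows that the continuous function $\int b_1(\xi/\rho)U(P,\xi)d\xi$ vanishes when $|x_j-x_j^0|<\delta$ for all $j$.
\end{proof}

The third consequence is not needed later. It was conjectured by de Jeu \cite{deJ2}, and special cases are proved in \cite{deJ2,AAS}.

\begin{corollary}\label{pw}
Let ${\rm Re}\,\kappa\ge0$ and let $S$ be a non-empty, compact, convex and $W$-invariant set. The Dunkl transform maps the smooth functions supported in $S$ bijectively onto the entire functions $F$ which satisfy, for every $M$,
\[
|F(\zeta)|\le C_M(1+|\zeta|)^{-M}\exp\Bigl(\max_{x\in S}\ip{x}{{\rm Im}\,\zeta}\Bigr).
\]
\end{corollary}

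\begin{proof}
It is known that the transform is injective and maps into this space \cite{deJ,deJ2}. By (D3) it remains to show that
\begin{equation}\label{pw1}
\int_VF(\xi)E(-x,\xi)\upsilon(\xi)d\xi=0,\qquad x\notin S.
\end{equation}
By the classical Paley--Wiener theorem, $F$ is the Euclidean Fourier transform of a smooth function supported in $S$. Let $\kappa\ge0$, and take $f\in C_c^\infty$ supported in the unit ball with $\hat f(0)=1$. Lemma \ref{speed} shows that $F(\xi)\hat f(\varepsilon\xi)$ is the transform of a function supported within distance $\varepsilon$ of $S$. Letting $\varepsilon\to0$ gives (\ref{pw1}). By (D4), the integral in (\ref{pw1}) is holomorphic for ${\rm Re}\,\kappa>0$ and continuous for ${\rm Re}\,\kappa\ge0$, so it vanishes for all these $\kappa$.
\end{proof}

\subsection{The kernel in the Laplace domain}

For a polynomial $p$ on $V$ we define a distribution on $\Vr^3$ by
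\[
K_p(P)=\int_Vp(\xi)U(P,\xi)\,d\xi ,
\]
where the pairing with a test function $\Phi\in C_c^\infty(\Vr^3)$ is taken first. The function $\int\Phi(P)U(P,\xi)dP$ decreases rapidly in $\xi$. Indeed, $\Delta_\kappa$ acting in $x_1$ multiplies $U$ by $-|\xi|^2$, and its transpose is a continuous operator on $C_c^\infty(\Vr^3)$. We write $K=K_1$. This is the kernel of $\Lambda$ with respect to the weight, so
\[
\supp K=\Sigma\cap\Vr^3 .
\]
By (D1), the Dunkl operators in any one of the three variables act by
\begin{equation}\label{xeq}
T_v^{(x_j)}K_p=-iK_{\ip{v}{\cdot}p},\qquad j=1,2,3.
\end{equation}

A second set of equations comes from the variable $\xi$. Let $\sigma_\alpha^j$ act on functions of $P$ by replacing $x_j$ with $r_\alpha x_j$, and put
\[
\Omega_\alpha=\kappa(\alpha)(\sigma_\alpha^1+\sigma_\alpha^2+\sigma_\alpha^3-1).
\]
Since $E$ is symmetric and $E(x,r_\alpha\xi)=E(r_\alpha x,\xi)$, the derivative in $\xi$ is
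\begin{equation}\label{xieq}
\partial_vE(x,\xi)=-i\ip{v}{x}E(x,\xi)-\sum_{\alpha\in\cR_+}\kappa(\alpha)\frac{\ip{\alpha}{v}}{\ip{\alpha}{\xi}}\bigl(E(x,\xi)-E(r_\alpha x,\xi)\bigr).
\end{equation}
We apply this to the three factors of $U$ and add the derivative of the weight. For an edge $\omega$ and $\xi\in\Vr$, this yields
\begin{equation}\label{Ueq}
\partial_\omega U=-i\ip{\omega}{X}U+\sum_{\alpha\in\cR_+\setminus\cR_\omega}\frac{\ip{\alpha}{\omega}}{\ip{\alpha}{\xi}}\,\Omega_\alpha U .
\end{equation}

On a chamber $C'$ with edges $\omega_1,\dots,\omega_n$, write $\xi=t_1\omega_1+\dots+t_n\omega_n$. The $t_j>0$ are our auxiliary variables. Up to a constant Jacobian, the Laplace transform with respect to them is
\[
F_p(s,P)=\int_{C'}e^{-\ip{s}{\xi}}p(\xi)U(P,\xi)\,d\xi,\qquad\ip{s}{\omega_j}>0\quad(j=1,\dots,n).
\]
Put
\[
\pi_\omega(\xi)=\prod_{\alpha\in\cR_+\setminus\cR_\omega}\ip{\alpha}{\xi},
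\]
and write $p/\alpha$ for $p(\xi)/\ip{\alpha}{\xi}$.

\begin{theorem}\label{laplace}
Let $\omega$ be any edge and $p$ a polynomial divisible by $\pi_\omega$. For every chamber $C'$ we have
\begin{equation}\label{lap}
\ip{\omega}{s+iX}\,F_p=F_{\partial_\omega p}+\sum_{\alpha\in\cR_+\setminus\cR_\omega}\ip{\alpha}{\omega}\,\Omega_\alpha F_{p/\alpha},
\end{equation}
where the inner product is extended bilinearly. Consequently, as distributions on $\Vr^3$,
\begin{equation}\label{lap0}
i\ip{\omega}{X}\,K_p=K_{\partial_\omega p}+\sum_{\alpha\in\cR_+\setminus\cR_\omega}\ip{\alpha}{\omega}\,\Omega_\alpha K_{p/\alpha}.
\end{equation}
\end{theorem}

\begin{proof}
A line parallel to $\omega$ meets $C'$ in an interval. A finite endpoint of this interval lies on a wall $\alpha^\perp$ with $\alpha\notin\cR_\omega$, and $p$ vanishes there. At an infinite endpoint, $e^{-\ip{s}{\xi}}$ decays exponentially. Hence the integral of $\partial_\omega(e^{-\ip{s}{\xi}}pU)$ over $C'$ is zero, and (\ref{Ueq}) turns this into (\ref{lap}). Now replace $s$ by $\varepsilon s$, let $\varepsilon\to0$ and sum over the chambers. After pairing with a test function, dominated convergence gives (\ref{lap0}).
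\end{proof}

\begin{remark}
The factors $\ip{\omega}{s+iX}$ play the part of the linear factors of the polynomials $P_n(s)$ and $A(s,q)$ in \cite{CDL}.
\end{remark}

Equation (\ref{xeq}) raises the degree of $p$ by one, and (\ref{lap0}) lowers it by one. The next lemma allows us to close the system.

\begin{lemma}\label{null}
Every homogeneous polynomial of sufficiently large degree is a sum $\sum_\omega p_\omega$ over the edges, with $p_\omega$ homogeneous of the same degree and divisible by $\pi_\omega$.
\end{lemma}

\begin{proof}
By the Nullstellensatz it suffices to show that the $\pi_\omega$ have no common complex zero $\zeta\neq0$. The roots orthogonal to $\zeta$ span a proper subspace of $V$. It lies in a hyperplane $\omega^\perp$ spanned by roots, and then $\pi_\omega(\zeta)\neq0$.
\end{proof}

Fix an even integer $N=2m>0$ such that the lemma applies in degree $N+1$. Let $Y(P)$ be the vector with components $K_p(gP)$, where $g\in W^3$ and $p$ runs through the monomials of degree $N$. Let $\cA\subset V^3$ be the union of the hyperplanes
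\[
\ip{\omega}{X(gP)}=0,\qquad \omega\ \mbox{an edge},\quad g\in W^3 .
\]

\begin{theorem}\label{system}
On $\Vr^3\setminus\cA$, every first order partial derivative of $Y$ has the form
\begin{equation}\label{fuchs}
\partial Y=\Bigl(\sum_\ell\frac{A_\ell}{\ell(P)}\Bigr)Y,
\end{equation}
where the $A_\ell$ are constant matrices and $\ell$ runs through the linear forms $\ip{\alpha}{x_j}$ and $\ip{\omega}{X(gP)}$. In particular, $Y$ is real analytic there. Moreover, all $K(gP)$, $g\in W^3$, are real analytic on any open subset of $\Vr^3$ on which $Y$ is real analytic.
\end{theorem}

\begin{proof}
By (\ref{xeq}), a derivative of $K_p(gP)$ is the sum of a term $K_q(gP)$, with $q$ homogeneous of degree $N+1$, and of constant multiples of components of $Y$ divided by forms $\ip{\alpha}{x_j}$. Decompose $q$ by Lemma \ref{null} and apply (\ref{lap0}) at $gP$ to each part. This gives (\ref{fuchs}). Differentiating once more expresses the Euclidean Laplacian of $Y$ through terms of lower order with analytic coefficients. So $Y$ is analytic by elliptic regularity.

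Finally, (\ref{xeq}) gives
\[
\sum_{j=1}^3\bigl(\Delta_\kappa^{(x_j)}\bigr)^mK=3(-1)^mK_{|\xi|^{N}} .
\]
For the vector $(K(gP))_g$, this is a differential system with analytic coefficients on $\Vr^3$. Its principal part is the scalar elliptic operator $\sum_j\Delta_{x_j}^m$, and its right-hand side is a constant matrix applied to $Y$. Elliptic regularity gives the last assertion.
\end{proof}

\subsection{Expansion of the Dunkl kernel along an edge}

To decide which parts of $\cA$ carry singularities, we compare $E$ with $E^\omega$. Fix an edge $\omega$, write $\xi=t\omega+\eta$ with $\eta\perp\omega$, and put
\[
\Gamma_\omega=\{\xi\in V:\ip{\alpha}{\xi}\ip{\alpha}{\omega}>0\ \mbox{ for all }\alpha\in\cR\setminus\cR_\omega\}.
\]
This is an open convex cone containing $\omega$. These cones cover $V\setminus\{0\}$: if $\xi=\sum t_j\omega_j$ lies in a closed chamber and $t_j>0$, then $\xi\in\Gamma_{\omega_j}$.

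\begin{lemma}\label{expansion}
Let $\Gamma'\subset\Gamma_\omega\cup\{0\}$ be a closed convex cone with $\omega$ in its interior, let $L\subset\Vg$ be compact and let $J\ge1$. There are functions $a_h(x,\xi)$, $h\in W$, smooth in $\xi\in\Gamma_\omega$, such that
\[
E(x,\xi)=\sum_{h\in W}a_h(x,\xi)\,e^{-it\ip{hx}{\omega}}E^\omega(\pr_\omega hx,\eta)+O(|\xi|^{-J})
\]
and $\partial_\xi^\beta a_h(x,\xi)=O(|\xi|^{-|\beta|})$ for every $\beta$. The estimates are uniform for $x\in L$ as $\xi\to\infty$ in $\Gamma'$.
\end{lemma}

\begin{proof}
Factor $\upsilon(\xi)=\upsilon^\omega(\eta)\upsilon'(\xi)$, where $\upsilon'$ contains the roots outside $\cR_\omega$. On $\Gamma_\omega$ the function $\upsilon'$ is smooth, positive and homogeneous. Consider the vector
\[
u(\xi)=\bigl(\upsilon'(\xi)^{1/2}E(gx,\xi)\bigr)_{g\in W}.
\]
Put $D_v={\rm diag}(-i\ip{gx}{v})$ and $(S_\alpha u)_g=u_{r_\alpha g}$. Then (\ref{xieq}) becomes
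\begin{equation}\label{ueq}
\partial_vu=D_vu-\sum_{\alpha\in\cR_+\cap\cR_\omega}\kappa(\alpha)\frac{\ip{\alpha}{v}}{\ip{\alpha}{\eta}}(1-S_\alpha)u+B_vu,
\end{equation}
where
\[
B_v(\xi)=\sum_{\alpha\in\cR_+\setminus\cR_\omega}\kappa(\alpha)\frac{\ip{\alpha}{v}}{\ip{\alpha}{\xi}}S_\alpha .
\]
For $v=\omega$ the sum in (\ref{ueq}) is absent. With $D=D_\omega$ and $B=B_\omega$, we thus have $\partial_tu=(D+B)u$ on all of $\Gamma_\omega$.

\begin{enumerate}
\item We first remove $B$ by the classical block diagonalization at an irregular singular point, cf.\ \cite{Wa}. Put $g$ and $h$ in the same block if $g^{-1}\omega=h^{-1}\omega$. As $x\in\Vg$, these blocks correspond exactly to the eigenspaces of $D$. Split every matrix as $M=M^{\rm d}+M^{\rm o}$, with $M^{\rm d}$ its block diagonal part. The map $M\mapsto[D,M]$ is invertible on matrices with $M^{\rm d}=0$, uniformly for $x\in L$. Also $B^{\rm d}=0$, because $r_\alpha\omega\neq\omega$ for $\alpha\notin\cR_\omega$.

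Set $Q_0=I$, and define $Q_j$ for $j\ge1$ by
\[
[D,Q_j^{\rm o}]=\partial_tQ_{j-1}-BQ_{j-1},\qquad
Q_j^{\rm d}(\xi)=-\int_0^\infty(BQ_j^{\rm o})^{\rm d}(\xi+\tau\omega)\,d\tau .
\]
The second formula and $B^{\rm d}=0$ give $(\partial_tQ_j-BQ_j)^{\rm d}=0$. This also holds for $j=0$, so the first equation is solvable at every step. On a cone such as $\Gamma'$ we have $|\xi+\tau\omega|\ge c'(|\xi|+\tau)$ for $\tau\ge0$, with some $c'>0$. By induction, the integrals converge and $Q_j$ is smooth on $\Gamma_\omega$ and homogeneous of degree $-j$, with bounds uniform for $x\in L$. The sum $Q=Q_0+\dots+Q_J$ satisfies
\[
\partial_tQ-[D,Q]-BQ=\partial_tQ_J-BQ_J=O(|\xi|^{-J-1}).
\]

\item For large $\xi\in\Gamma'$ the matrix $Q$ is close to $I$, and we write $u=Qe^{tD}\psi$. As $e^{tD}$ is unitary, we get $|\partial_t\psi|\le C|\xi|^{-J-1}|\psi|$. By Gronwall's inequality, $\psi(t\omega+\eta)$ has a limit $\phi(\eta)$ as $t\to\infty$, and
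\begin{equation}\label{err}
|\psi(\xi)-\phi(\eta)|\le C|\xi|^{-J}|\psi(\xi)|\le C|\xi|^{-J}\upsilon'(\xi)^{1/2}.
\end{equation}
For $\eta$ in a bounded set, all the half-lines can be started at a common value of $t$. Hence $u(t\omega+\eta)$ stays bounded and $e^{-tD}u(t\omega+\eta)\to\phi(\eta)$, uniformly for such $\eta$ and for $x\in L$. In particular, $\phi$ is continuous and $\phi(0)$ is bounded for $x\in L$.

\item We now identify $\phi$. For $v\perp\omega$, multiply (\ref{ueq}) by $e^{-tD}$. This matrix commutes with $D_v$, and with $S_\alpha$ for $\alpha\in\cR_\omega$. Since $B_v=O(1/t)$, the derivatives converge locally uniformly away from the walls of $\cR_\omega$, and there
\[
\partial_v\phi=D_v\phi-\sum_{\alpha\in\cR_+\cap\cR_\omega}\kappa(\alpha)\frac{\ip{\alpha}{v}}{\ip{\alpha}{\eta}}(1-S_\alpha)\phi .
\]
For $\alpha\in\cR_\omega$ we have $E(r_\alpha gx,t\omega)=E(gx,t\omega)$, and so $S_\alpha\phi(0)=\phi(0)$. By (\ref{xieq}) for $\cR_\omega$, the vector $\bigl(\phi_g(0)E^\omega(\pr_\omega gx,\eta)\bigr)_g$ therefore solves the same system. Let $\delta$ be its difference with $\phi$. The $S_\alpha$ are unitary involutions and $D_v$ is skew-Hermitian. Along any ray $\eta=r\theta$, $r>0$, outside the walls we thus have
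\[
\frac{d}{dr}|\delta|^2=-\frac1r\sum_{\alpha\in\cR_+\cap\cR_\omega}\kappa(\alpha)|(1-S_\alpha)\delta|^2\le0 .
\]
As $\delta$ is continuous and $\delta(0)=0$, it vanishes identically.
\end{enumerate}

The lemma follows from (\ref{err}) and the component $g=1$ of $u=Qe^{tD}\psi$, with $a_h=(\upsilon')^{-1/2}Q_{1,h}\,\phi_h(0)$.
\end{proof}

\begin{remark}
Ordinary differential equations for the vector $(E(gx,\xi))_g$ go back to \cite{O,deJ}. They were used for asymptotics inside a chamber in \cite{RdJ}, and for uniform bounds in \cite{La,CLWW}. Here we need an expansion to all orders which is valid across the walls through $\omega$.
\end{remark}

\subsection{Smoothness and unique continuation}

\begin{definition}
A point $P\in V^3$ is critical if there are an edge $\omega$ and $g\in W^3$ such that
\[
\ip{\omega}{X(gP)}=0\qquad\mbox{and}\qquad\pr_\omega(gP)\in\Sigma^\omega .
\]
\end{definition}

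For sums of Hermitian matrices, this corresponds to triples that are simultaneously block diagonal. In that setting it is classical that such triples account for the singularities of the density, cf.\ \cite{He}. The next lemma is the substitute for general $\kappa$.

\begin{lemma}\label{smooth}
If $P_0\in\Vg^3$ is not critical, then every $K_p$ is $C^\infty$ near $P_0$.
\end{lemma}

\begin{proof}
We claim that there is a neighbourhood of $P_0$ on which, for every $b\in C_c^\infty(V\setminus\{0\})$,
\begin{equation}\label{dyadic}
\int_Vb(\xi/\rho)U(P,\xi)\,d\xi=O(\rho^{-\infty})
\end{equation}
uniformly in $P$. By a partition of unity we may assume that $\supp b\subset\Gamma_\omega$ for some edge $\omega$. Insert Lemma \ref{expansion} in the three factors of $U$. Up to an error $O(\rho^{n+2\langle\kappa\rangle-J})$, the integral becomes
\[
\rho^{2\langle\kappa\rangle}\sum_{h\in W^3}\int_{\mR}\int_{\omega^\perp}b_h\Bigl(\frac t\rho,\frac\eta\rho\Bigr)e^{-it\ip{\omega}{X(hP)}}\,U^\omega(\pr_\omega(hP),\eta)\,d\eta\,dt .
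\]
Here the functions
\[
b_h(\xi)=\rho^{-2\langle\kappa\rangle}b(\xi)\,\upsilon'(\rho\xi)\prod_{j=1}^3a_{h_j}(x_j,\rho\xi)
\]
depend on $P$ and $\rho$, but remain in a bounded subset of $C_c^\infty(V)$.

If $\ip{\omega}{X(hP_0)}\neq0$, repeated integration by parts in $t$ shows that the term with index $h$ is $O(\rho^{-\infty})$ near $P_0$. If $\ip{\omega}{X(hP_0)}=0$, the same equality holds with $h$ replaced by any element of $W_\omega^3h$. Since $P_0$ is not critical, the $W_\omega^3$-orbit of $\pr_\omega(hP_0)$ does not meet $\Sigma^\omega$. By Lemma \ref{decay} for $\cR_\omega$, the integral over $\eta$ is then $O(\rho^{-\infty})$, uniformly in $t$, and $t$ ranges over an interval of length $O(\rho)$. In both cases the neighbourhood is independent of $b$ and $J$. As $J$ is arbitrary, (\ref{dyadic}) follows.

By (\ref{dyadic}), a dyadic decomposition of the integral defining $K_p$ converges uniformly near $P_0$. The hypotheses are $W^3$-invariant, so all $K_p$ are continuous on one $W^3$-invariant neighbourhood of $P_0$. By (\ref{xeq}) their first derivatives are continuous there too, and by induction so are all derivatives.
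\end{proof}

We now combine this lemma with the fact that the poles in (\ref{fuchs}) are simple.

\begin{theorem}\label{uc}
Let $O\subset\Vr^3$ be a convex open set without critical points. If $W^3O'$ is disjoint from $\Sigma$ for some non-empty open set $O'\subset O$, then $W^3O$ is disjoint from $\Sigma$.
\end{theorem}

\begin{proof}
The distribution $K$ vanishes on $W^3O'$. By (\ref{xeq}) so do all $K_p$, and thus $Y=0$ on $O'$. The set $O\setminus\cA$ is a finite union of convex open cells, and $Y$ is analytic on each of them. Hence $Y$ vanishes on at least one cell.

Suppose that $Y=0$ on a cell, and consider a second cell having a common facet with it inside $O$. The equation of a hyperplane of $\cA$ involves all three variables, while the hyperplanes removed in $\Vg^3$ each involve only one. So the facet contains a relatively interior point $P_0\in\Vg^3$ which lies on just one hyperplane of $\cA$. Near $P_0$, let $d$ be the signed distance to this hyperplane, positive in the second cell. By Lemma \ref{smooth}, $Y$ is smooth near $P_0$. It vanishes for $d<0$, and therefore to infinite order at $d=0$. On every short normal segment near $P_0$, (\ref{fuchs}) gives $|\partial_dY|\le C|Y|/d$ for $d>0$. Hence
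\[
|Y(d)|\le(d/\varepsilon)^C\,|Y(\varepsilon)|,\qquad0<\varepsilon<d .
\]
Letting $\varepsilon\to0$, we find that $Y$ vanishes on an open subset of the second cell, and so on all of it.

Since $O$ is convex, any two cells are joined by a chain of adjacent cells. Thus $Y=0$ on $O\setminus\cA$, and by Lemma \ref{smooth} also on $O\cap\Vg^3$. In other words, $Y=0$ on $O\setminus Z$, where $Z=\cA\setminus\Vg^3$ is a finite union of subspaces of codimension two. The set $O\setminus Z$ is connected, and by Theorem \ref{system} all $K(gP)$ are analytic on it. They vanish on $O'\setminus Z$, hence on $O\setminus Z$. So the open set $W^3O$ does not meet $\Sigma\cap\Vg^3$, and Lemma \ref{dense} completes the proof.
\end{proof}

\section{The support of the Dunkl translation}\label{support}

\subsection{Arbitrary reflection groups}

Theorem \ref{uc} suggests the following construction, which does not involve $\kappa$.

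\begin{definition}\label{cone}
For $V=\{0\}$ put $\cH(\emptyset)=\{0\}$. In positive rank, let $\cH_0(\cR)$ be the set of $P\in V^3$ for which there are an edge $\omega$ and $g\in W^3$ with
\[
\ip{\omega}{X(gP)}=0\qquad\mbox{and}\qquad\pr_\omega(gP)\in\cH(\cR_\omega).
\]
Let $\cH_+(\cR)$ be the closed convex hull of $\cH_0(\cR)\cap\overline{C}^{\,3}$, and put $\cH(\cR)=W^3\cH_+(\cR)$.
\end{definition}

By induction these sets are cones. The set $\cH(\cR)$ is closed, and it contains $\cH_0(\cR)$ because the latter is $W^3$-invariant.

\begin{ex}\label{rankone}
In rank one, $\cH_0$ is given by $x_1\pm x_2\pm x_3=0$. Hence $\cH$ consists of the triples for which $|x_1|,|x_2|,|x_3|$ satisfy the triangle inequalities.
\end{ex}

\begin{theorem}\label{main}
For every finite reflection group and every multiplicity function $\kappa\ge0$, we have $\Sigma(\cR,\kappa)\subset\cH(\cR)$. Equivalently, for all $x,y\in V$,
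\[
\supp\gamma_{x,y}\subset\{z\in V:(x,y,-z)\in\cH(\cR)\}.
\]
\end{theorem}

\begin{proof}
We use induction on the rank, the case of rank zero being trivial. By the induction hypothesis, $\Sigma^\omega\subset\cH(\cR_\omega)$ for every edge. So all critical points lie in $\cH_0(\cR)$.

Let $P=(x_1,x_2,x_3)\in C^3\setminus\cH_+(\cR)$. As $\cH_+(\cR)$ is a closed convex cone, there is a linear form $\ell$ on $V^3$ with $\ell\le0$ on $\cH_+(\cR)$ and
\[
\ell(P)=\ell_1(x_1)+\ell_2(x_2)+\ell_3(x_3)>0 .
\]
The convex open set $O=C^3\cap\{\ell>0\}$ contains $P$ and has no critical points. Choose $j$ with $\ell_j(x_j)>0$. Multiplying $x_j$ by a large positive number, we reach a point of $O$ at which $|x_j|$ exceeds the sum of the other two lengths. By Lemma \ref{triangle}, this point has a neighbourhood $O'\subset O$ with $W^3O'\cap\Sigma=\emptyset$. Theorem \ref{uc} now shows that $W^3P$ does not meet $\Sigma$.

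We have proved that $\Sigma\cap\Vr^3\subset\cH(\cR)$. Lemma \ref{dense} gives $\Sigma\subset\cH(\cR)$, and the second formulation follows from (\ref{sigma}).
\end{proof}

\subsection{Weyl groups and the Dunkl Bessel function}

The Dunkl Bessel function $\mathcal{J}(x,\xi)=|W|^{-1}\sum_{g\in W}E(gx,\xi)$ satisfies a product formula with the $W$-invariant distribution
\[
\gamma^W_{x,y}=|W|^{-2}\sum_{g,h\in W}\gamma_{gx,hy}.
\]
The corresponding trilinear form $\Lambda^W$ is obtained by applying $\Lambda$ to the $W$-averages of $f_1,f_2,f_3$. Its support $\Sigma^W$ is $W^3$-invariant and contained in $W^3\Sigma$, and (\ref{sigma}) holds for $\Sigma^W$ and $\gamma^W_{x,y}$. On $\Vr^3$, the kernel of $\Lambda^W$ is the average of the $K(gP)$.

Now let $W$ be the Weyl group of a compact semisimple Lie algebra $\fg$, with Cartan subalgebra $V$ and an invariant inner product. Denote the adjoint orbit of $x\in V$ by $\cO_x$. The Horn cone, or eigencone, is
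\[
\Eig(\fg)=\{P\in V^3:0\in\cO_{x_1}+\cO_{x_2}+\cO_{x_3}\}.
\]
We need two known facts.

\begin{itemize}
\item[(L1)] \cite{BS,KLM,Ku} The set $\Eig(\fg)\cap\overline{C}^{\,3}$ is a closed convex polyhedral cone with non-empty interior. Its defining inequalities are given by Schubert calculus.
\item[(L2)] \cite{deJ2} For $\kappa\equiv1$, $\mathcal{J}(x,\xi)$ is the average of $e^{-i\ip{A}{\xi}}$ over $A\in\cO_x$ with respect to the invariant probability measure.
\end{itemize}

\begin{theorem}\label{weyl}
Let $W$ be the Weyl group of $\fg$.
\begin{enumerate}
\item We have $\cH(\cR)=\Eig(\fg)$. Hence, for all $\kappa\ge0$ and $x,y\in V$,
\[
\supp\gamma_{x,y}\subset V\cap(\cO_x+\cO_y),
\]
and the same holds for $\gamma^W_{x,y}$.
\item There is a real analytic function on the set of positive multiplicity functions, non-zero at $\kappa\equiv1$, outside whose zero set
\[
\Sigma^W=W^3\Sigma=\Eig(\fg).
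\]
In particular, equality holds for almost every $\kappa$, and for all constant $\kappa$ outside a discrete subset of $(0,\infty)$.
\end{enumerate}
\end{theorem}

\begin{proof}
We prove $\cH(\cR)\subset\Eig(\fg)$ by induction on the rank. The centralizer of an edge $\omega$ in $\fg$ is $\mR\omega\oplus\fg_\omega$, where $\fg_\omega$ is semisimple or zero, with Cartan subalgebra $\omega^\perp$ and Weyl group $W_\omega$. Suppose that $\ip{\omega}{X(P)}=0$ and $\pr_\omega P\in\cH(\cR_\omega)$. By the induction hypothesis there are $A_j\in\fg_\omega$, conjugate in $\fg_\omega$ to $\pr_\omega x_j$, with sum zero. The elements $\ip{x_j}{\omega}\omega+A_j$ lie in $\cO_{x_j}$ and also have sum zero. As $\Eig(\fg)$ is $W^3$-invariant, it contains $\cH_0(\cR)$, and by (L1) it contains $\cH(\cR)$.

Next let $\kappa\equiv1$. Let $\nu_{x,y}$ be the law of the dominant representative of $A+B$, where $A\in\cO_x$ and $B\in\cO_y$ are independent and uniformly distributed. By (L2) and the invariance of the law of $A+B$,
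\[
\mathcal{J}(x,\xi)\mathcal{J}(y,\xi)=\int\mathcal{J}(z,\xi)\,d\nu_{x,y}(z).
\]
By the inversion formula, $\gamma^W_{x,y}$ is the $W$-average of $\nu_{x,y}$, and its support is $V\cap(\cO_x+\cO_y)$. Thus $\Sigma^W=\Eig(\fg)$ for $\kappa\equiv1$. Theorem \ref{main} gives $\Eig(\fg)\subset\cH(\cR)$, and the first part follows.

For the second part, consider the finitely many components $\mathcal{C}$ of $C^3\setminus\cA$ that meet $\Eig(\fg)$. For each of them we can choose $f_j\in C_c^\infty(C)$, with the product of the supports inside $\mathcal{C}$, such that $\Lambda^W(f_1,f_2,f_3)\neq0$ at $\kappa\equiv1$. This number is holomorphic in $\kappa$ for ${\rm Re}\,\kappa>0$. Indeed, the integrand is holomorphic by (D4), and the identity $|\xi|^{2M}\hat f=((-\Delta_\kappa)^Mf)^\wedge$ makes its decay locally uniform in $\kappa$. Take the product of these functions of $\kappa$ over all $\mathcal{C}$.

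Where this product is non-zero, the kernel of $\Lambda^W$ is not identically zero on any $\mathcal{C}$. It is analytic there by Theorem \ref{system}, so $\mathcal{C}\subset\Sigma^W$. By (L1), $\Eig(\fg)\cap\overline{C}^{\,3}$ is the closure of its interior, and is therefore covered by the closures of the sets $\mathcal{C}$. This gives $\Eig(\fg)\subset\Sigma^W\subset W^3\Sigma\subset\Eig(\fg)$.
\end{proof}

For the symmetric group acting on $\mR^n$, we take $\fg=\mathfrak{su}(n)$ and split off the direction $(1,\dots,1)$.

\begin{corollary}\label{typeA}
Let $W=S_n$ and $\kappa\ge0$. If $z$ lies in the support of $\gamma_{x,y}$ or of $\gamma^W_{x,y}$, then there are Hermitian $n\times n$ matrices $A,B$ such that $A$, $B$ and $A+B$ have eigenvalues $x$, $y$ and $z$. Hence the decreasing rearrangements of $x,y,z$ satisfy all of Horn's inequalities.
\end{corollary}

\begin{remark}
With $\beta=2\kappa$, the distribution $\gamma^W_{x,y}$ is the $\beta$-addition of spectra from random matrix theory \cite{GM}. For $\beta=1,2,4$ it is known to be supported on the same Horn polytope, see \cite{Fu}. Corollary \ref{typeA} shows that it stays inside this polytope for every $\beta\ge0$.
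\end{remark}

\subsection{Dihedral groups}

Let $W=I_k$ be the dihedral group of order $2k$, $k\ge2$. The edges are the unit vectors on the mirrors, and the orbit of an edge $\omega$ consists of $k$ equally spaced points on the unit circle. Let
\[
\lambda_1(x)\ge\dots\ge\lambda_k(x)
\]
be the numbers $\ip{x}{\theta}$, $\theta\in W\omega$, in decreasing order. If $x$ makes an angle $\varphi$ with $\omega$, they are $|x|\cos(\varphi+2\pi l/k)$, $l=0,\dots,k-1$. The same numbers occur in the factorizations of \cite{CDL}.

\begin{corollary}\label{dihedral}
Let $W=I_k$, $\kappa\ge0$ and $z\in\supp\gamma_{x,y}$. For every edge $\omega$, there are Hermitian $k\times k$ matrices $A,B$ such that $A$, $B$ and $A+B$ have eigenvalues $\lambda(x)$, $\lambda(y)$ and $\lambda(z)$. In particular,
\[
\lambda_{i+j-1}(z)\le\lambda_i(x)+\lambda_j(y),\qquad i+j-1\le k .
\]
\end{corollary}

\begin{proof}
Let $H$ be the $W^3$-invariant set of all $P$ for which there are Hermitian matrices with eigenvalues $\lambda(x_1),\lambda(x_2),\lambda(x_3)$ and sum zero. Any two points of $W\omega$ are exchanged by a reflection in $W$. So the order of the numbers $\ip{x}{\theta}$ is constant on $C$, and $\lambda$ is linear on $\overline{C}$. By (L1) for $\mathfrak{su}(k)$, the set $H\cap\overline{C}^{\,3}$ is closed and convex. In view of Theorem \ref{main}, it suffices to show that $\cH_0(\cR)\subset H$.

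Let $\omega'$ be an edge with unit normal $\nu$. By Example \ref{rankone}, we have to consider triples $x_j=a_j\omega'+b_j\nu$ with $\sum a_j=0$ and with $|b_1|,|b_2|,|b_3|$ satisfying the triangle inequalities. There are then Hermitian $2\times2$ matrices $B_j$ with eigenvalues $\pm b_j$ and sum zero. The orbit $W\omega$ is symmetric about the mirror through $\omega'$. To each of its pairs $c_1\omega'\pm c_2\nu$ with $c_2\neq0$ attach the blocks $c_1a_jI+c_2B_j$, and to each of its points $\pm\omega'$ the scalars $\pm a_j$. The three resulting block diagonal matrices have eigenvalues $\lambda(x_j)$ and sum zero.
\end{proof}

\begin{remark}
Inequalities of this type for triangles in buildings with dihedral Weyl group were studied in \cite{BK}.
\end{remark}

\begin{remark}
The inclusion of Theorem \ref{main} holds without exception. Equality has been proved only for Weyl groups and outside the zero set in Theorem \ref{weyl}. We do not know whether it holds for every $\kappa>0$, or for non-crystallographic groups. Our arguments make no statement about the sign of $\gamma^W_{x,y}$.
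\end{remark}

\end{document}
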